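\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\Lp}{\Lambda^{\mathrm p}}
\newcommand{\Ln}{\Lambda^{\mathrm n}}

\title{T-Curves with Non-Algebraic Complex Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Combinatorial patchworking turns a signed lattice triangulation into a curve in the real projective plane, called a T-curve. When the triangulation is convex, Viro's theorem says that this curve, together with its complex orientations, is realized by a real algebraic curve. We show that the convexity hypothesis cannot be removed from this statement: in every odd degree $d\ge 9$ there is a primitive T-curve whose complex scheme is not that of any real algebraic curve of degree $d$. This answers a question of Itenberg and Shustin in the plane. The obstruction is an inequality of Orevkov, and we show that T-curves can exceed his bound asymptotically by a factor of $13/12$. We also give a negative answer to Orevkov's question on the swapping of parallel ovals.
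\end{abstract}

\maketitle

\section{Introduction}

In~\cite{Viro}, Viro developed \emph{patchworking}, a method for assembling real algebraic varieties from simple pieces. In its combinatorial form, it takes a lattice triangulation of the triangle with vertices $(0,0)$, $(d,0)$, $(0,d)$ and a sign at each vertex, and returns a piecewise linear curve in $\RP^2$, a \emph{T-curve} of degree $d$. If the triangulation is convex, then the T-curve is isotopic to a real algebraic curve of degree $d$, and its complex orientations can be read off from the triangulation. T-curves were used to disprove the Ragsdale conjecture~\cite{IV}, and they are one of the origins of tropical geometry.

Positive tropical varieties~\cite{SW} carry this idea to arbitrary ideals. For linear ideals, Ardila, Klivans and Williams~\cite{AKW} described them by the positive Bergman complex of an oriented matroid. They proved that this complex is a sphere whether or not the oriented matroid is realizable. A primitive T-curve is glued from the simplest of these objects, the positive Bergman fans of oriented matroids of rank two on three elements, and convexity plays the role of realizability. The gluing makes sense without it. It is an old problem to decide whether the result can then differ from every algebraic curve; see~\cite{DW, IS03}, and~\cite{BLR, AS} for recent accounts.

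Much of the evidence has suggested that it cannot. De Loera and Wicklin~\cite{DW} checked that T-curves of degree at most six are isotopic to algebraic curves, and Parenti~\cite{Parenti} proved Rokhlin's complex orientation formula for T-curves. Itenberg and Shustin showed that every T-curve is the real part of a conjugation invariant surface in $\CP^2$. This surface is isotopic to an algebraic curve~\cite{IS03}, and it can be made pseudoholomorphic~\cite{IS02}. They asked whether it is always \emph{equivariantly} isotopic to a real algebraic curve \cite[Introduction, Question 3]{IS03}. Bertrand and Brugall\'e proved that convexity is not needed for trigonal T-curves~\cite{BB06}. They also found curves on ruled surfaces, glued from more complicated pieces, whose position with respect to the ruling is not algebraic~\cite{BB08}.

We show that the answer to the question of Itenberg and Shustin is negative, already for primitive T-curves in the plane. In every odd degree $d\geq 9$ we construct one whose complex scheme, that is, its isotopy type together with its complex orientations, is not realized by any real algebraic curve of degree $d$ (Theorem~\ref{main}). The examples are explicit, and each is specified by a graph with at most sixteen edges. The discrepancy can also be large: there are T-curves for which any algebraic curve with the same real locus, up to isotopy, would have to reverse a positive proportion of the ovals (Theorem~\ref{quadratic}).

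The only obstruction we use is an inequality of Orevkov~\cite{Orevkov}. He showed that it fails by one for certain pseudoholomorphic curves of degrees $d\equiv 9 \pmod{12}$, obtained by perturbing a triple curve. Our pinwheels were suggested by a tropical version of his triple cubic. They give pseudoholomorphic curves with non-algebraic complex schemes in all odd degrees $d\ge 9$. Orevkov asked whether a violation of his inequality can always be undone by swapping parallel ovals, and we show that it cannot (Theorem~\ref{noswap}).

Our results concern oriented curves of odd degree. We do not decide whether the \emph{unoriented} isotopy type of a plane T-curve can fail to be algebraic, and we do not treat even degrees.

Section~\ref{Schemes} reviews T-curves, complex schemes and Orevkov's inequality. In Section~\ref{Graph} we attach a T-curve $C_\Gamma$ to a plane graph $\Gamma$ and describe its components. In Section~\ref{Pinwheels} we introduce pinwheels and prove the main theorem. Section~\ref{Pseudo} contains the consequences for pseudoholomorphic curves, and Section~\ref{Size} the asymptotic construction.

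Throughout, $d=2k+1\geq 3$ is odd and $\Delta=\{(x,y)\in\R^2 : x,y\ge 0,\ x+y\le d\}$. We write $z=d-x-y$. A lattice segment or triangle is \emph{primitive} if its only lattice points are its vertices.

\section{Complex Schemes and T-Curves}\label{Schemes}

A nonsingular real algebraic curve $A\subset\CP^2$ is \emph{separating} if $A\setminus\R A$ is disconnected. Its two halves then induce two opposite orientations on $\R A$, the \emph{complex orientations}. The isotopy type of $\R A\subset\RP^2$, with this pair of orientations, is the \emph{complex scheme} of $A$~\cite{Rokhlin}. The same definitions apply to any oriented surface in $\CP^2$ on which conjugation acts reversing the orientation. The complex scheme is preserved by equivariant isotopies.

Let $C\subset\RP^2$ be a finite union of disjoint simple closed curves, exactly one of which, $J$, is one-sided. This is the case for curves of odd degree, and the other components are called \emph{ovals}. Since $\RP^2\setminus J$ is a disc, the regions of $\RP^2\setminus C$ can be oriented so that the orientation flips across every component of $C$. The two sides of $C$ then induce the same boundary orientation on $C$. We call it an \emph{alternating orientation}. It is unique up to reversing all components.

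Now let $C$ be oriented. For a component $O$ of $C$, put $\kappa(O)=1$ if its orientation agrees with the alternating one, and $\kappa(O)=-1$ otherwise. The number
\[
\delta(C)=\Big|\sum_O \kappa(O)\Big|
\]
does not change if either orientation is reversed. It is therefore an invariant of complex schemes.

\begin{theorem}\cite[Theorem 1.1]{Orevkov}\label{Orevkov}
If $A$ is a nonsingular separating real algebraic curve of degree $2k+1\geq 3$, then $\delta(\R A)\le (k-1)^2$.
\end{theorem}

Orevkov states this as the pair of inequalities
\begin{equation}\label{Ineq}
\Lp_+ +\Ln_- +1\ge \frac{l-k^2+2k}{2},\qquad
\Ln_+ +\Lp_- \ge \frac{l-k^2+2k}{2}.
\end{equation}
Here $l$ is the number of ovals, and $\Lp_\pm$ and $\Ln_\pm$ count the positive and negative ovals among the even and the odd ones, respectively. An oval $O$ is even if it lies inside an even number of other ovals. It is positive if $[O]=-2[J]$ in the homology of the M\"obius band outside $O$. For an alternating orientation, the even ovals are positive and the odd ones are negative. So the left sides in~\eqref{Ineq} count the components with $\kappa=\kappa(J)$ and those with $\kappa=-\kappa(J)$. They add up to $l+1$, and hence \eqref{Ineq} is equivalent to $\delta\le (k-1)^2$. The proof in~\cite{Orevkov} combines Abel's theorem with Gabard's bound on the degree of a separating morphism~\cite{Gabard}.

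We now recall the construction of T-curves. Identify $\Delta$ with the facet $x,y,z\ge 0$ of the octahedral sphere $|x|+|y|+|z|=d$. Let $T$ be a triangulation of $\Delta$ into primitive triangles, and let $s$ assign a sign $\pm1$ to each lattice point of $\Delta$. Reflect $T$ to the other facets $\e\Delta$, where $\e\in\{\pm1\}^3$, and put
\[
s(\e_1x,\e_2y,\e_3z)=\e_1^x\,\e_2^y\,\e_3^z\, s(x,y,z).
\]
In each triangle whose vertices do not all have the same sign, draw the midline which separates the signs. The union of these midlines is invariant under the antipodal map. Its image $C(T,s)\subset\RP^2$ is a \emph{primitive T-curve} of degree $d$. The triangulation $T$ is \emph{convex} if its triangles are the domains of linearity of a convex function on $\Delta$.

Each triangle $\tau$ of $T$ has four copies in $\RP^2$, and three of them contain a segment of $C(T,s)$. Folded back into $\tau$, these segments are the three midlines of $\tau$. An orientation of $C(T,s)$ is a \emph{complex orientation} if the three midlines form a directed cycle for every $\tau$. The T-curve is \emph{separating} if it has a complex orientation; see~\cite{Haas, Parenti}.

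This terminology agrees with the previous one. The \emph{complexification} $A(T,s)\subset\CP^2$ of~\cite{IS03} is an oriented surface with real part $C(T,s)$. It has one piece for each triangle $\tau$, namely the zero set of a trinomial, which is a pair of pants. The pieces are glued along circles lying over the interior edges of $T$, and the circles over the boundary edges are collapsed to points. Each pair of pants is cut by its three real arcs into two halves, which induce the two cyclic orientations of the midlines. A complex orientation of $C(T,s)$ thus selects one half of each piece. Since the orientations match at the real points of each gluing circle, the selected halves fit together to form a half of $A(T,s)$.

\begin{theorem}\label{Viro}
Let $C(T,s)$ be a primitive T-curve of degree $d$.
\begin{enumerate}
\item[1.] {\rm\cite{Viro, IS03}} If $T$ is convex, then $A(T,s)$ is equivariantly isotopic to a nonsingular real algebraic curve of degree $d$.
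\item[2.] {\rm\cite{IS02}} For any $T$, the surface $A(T,s)$ is equivariantly isotopic to a nonsingular real pseudoholomorphic curve of degree $d$.
\end{enumerate}
\end{theorem}

\section{The T-Curve $C_\Gamma$}\label{Graph}

In this section we describe a family of separating T-curves for which $\delta$ is easy to compute. The description is a variant of the calculus of twisted edges due to Haas~\cite{Haas, BBR}. We prove everything that we need, without assuming convexity.

Since $d$ is odd, at each lattice point of $\Delta$ either all of $x,y,z$ are odd, or exactly one is. In the first case the point has \emph{color} $0$. In the second it has color $1$, $2$ or $3$, according as $x$, $y$ or $z$ is odd. The ends of a primitive segment have different colors, and no point of $\partial\Delta$ has color $0$. The \emph{weight} of a lattice point $v$ is
\[
\w(v)=\begin{cases}-1&\text{if $v$ has color $0$,}\\ \phantom{-}1&\text{otherwise.}\end{cases}
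\]
The weight $\w(P)$ of a polygon $P$ is the sum of the weights of its interior lattice points. The triangle $\Delta$ has $k(2k-1)$ interior lattice points, and $k(k+1)/2$ of them have color $0$. Hence
\begin{equation}\label{Weight}
\w(\Delta)=(k-1)^2-1.
\end{equation}

Let $\Gamma$ be a graph in $\Delta$ whose edges are non-crossing primitive segments, each having one end of color $0$. For $\alpha\in\{1,2,3\}$, let $\Gamma_\alpha$ consist of the edges whose other end has color $\alpha$. We call $\Gamma$ \emph{admissible} if each $\Gamma_\alpha$ has even degree at every interior lattice point of $\Delta$. The graph $\Gamma$ cuts $\Delta$ into \emph{faces}. If $\Gamma$ is admissible, we can give each face $W$ a sign $\sigma(W)=\pm1$ which changes across every edge of $\Gamma$. We call $\sigma$ a \emph{shading}.

\begin{example}\label{MainExample}
Let $d=9$. The graph on the left of Figure~\ref{Fig} is the union of the paths
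\begin{align*}
\Gamma_1&:\ (3,0),\ (3,1),\ (3,2),\ (5,3),\ (5,4),\\
\Gamma_2&:\ (6,3),\ (5,3),\ (4,3),\ (1,5),\ (0,5),\\
\Gamma_3&:\ (0,4),\ (1,5),\ (2,4),\ (3,1),\ (2,0).
\end{align*}
Each path begins and ends on $\partial\Delta$, so the graph is admissible.
\end{example}

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.52]
\filldraw[fill=gray!35,thick] (3,2)--(5,3)--(4,3)--(1,5)--(2,4)--(3,1)--cycle;
\filldraw[fill=gray!35,thick] (6,3)--(5,3)--(5,4);
\filldraw[fill=gray!35,thick] (0,5)--(1,5)--(0,4);
\filldraw[fill=gray!35,thick] (2,0)--(3,1)--(3,0);
\draw (0,0)--(9,0)--(0,9)--cycle;
\foreach \x in {0,...,9}{\pgfmathtruncatemacro{\m}{9-\x}
  \foreach \y in {0,...,\m}{\fill (\x,\y) circle (2pt);}}
\foreach \x/\y in {1/1,3/1,5/1,7/1,1/3,3/3,5/3,1/5,3/5,1/7}
  {\filldraw[fill=white] (\x,\y) circle (4pt);}
\node at (5.5,1.5) {\tiny $W_1$};
\node at (1.5,6.5) {\tiny $W_2$};
\node at (1.5,2.5) {\tiny $W_3$};
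\begin{scope}[xshift=11cm]
\filldraw[fill=gray!35,thick] (2,3)--(1,1)--(2,2)--(3,1)--(3,2)--(5,5)--(4,4)--(1,3)--cycle;
\filldraw[fill=gray!35,thick] (0,2)--(1,1)--(0,1);
\filldraw[fill=gray!35,thick] (2,0)--(3,1)--(3,0);
\filldraw[fill=gray!35,thick] (7,0)--(5,5)--(8,0);
\filldraw[fill=gray!35,thick] (0,4)--(1,3)--(0,3);
\draw (0,0)--(11,0)--(0,11)--cycle;
\foreach \x in {0,...,11}{\pgfmathtruncatemacro{\m}{11-\x}
  \foreach \y in {0,...,\m}{\fill (\x,\y) circle (2pt);}}
\foreach \x/\y in {1/1,3/1,5/1,7/1,9/1,1/3,3/3,5/3,7/3,1/5,3/5,5/5,1/7,3/7,1/9}
  {\filldraw[fill=white] (\x,\y) circle (4pt);}
\end{scope}
\end{tikzpicture}
\caption{Admissible graphs in degrees $9$ and $11$. The points of color $0$ are white, and the faces with $\sigma=-1$ are gray.}
\label{Fig}
\end{figure}

A \emph{wall} is an edge of $\Gamma$ or a primitive segment of $\partial\Delta$. The walls at a lattice point $v$ divide a small neighborhood of $v$ in $\Delta$ into \emph{corners}. We write $(v,W)$ for a corner at $v$ in the face $W$. An interior lattice point which is not on $\Gamma$ is \emph{free}; it has a single corner. Every other corner lies between two walls, and we walk from corner to corner as follows. Leave the current corner, at $v$ say, through one of its walls $vw$.
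\begin{itemize}
\item If $vw$ is an edge of $\Gamma$, enter the corner at $w$ which is adjacent to $vw$ on the \emph{other} side.
\item If $vw\subset\partial\Delta$, enter the corner at $w$ which is adjacent to $vw$.
\end{itemize}
Then leave the new corner through its other wall, and continue. This partitions the corners into cyclic sequences, which we call \emph{tours}. The corner at a free point is a tour by itself.

\begin{proposition}\label{Tours}
Let $\Gamma$ be an admissible graph with shading $\sigma$. There is a separating primitive T-curve $C_\Gamma$ of degree $d$ whose components correspond to the tours of $\Gamma$. For suitable complex and alternating orientations, the component which visits the corner $(v,W)$ has $\kappa=\sigma(W)\,\w(v)$.
\end{proposition}

\begin{proof}
A set of non-crossing primitive segments extends to a primitive triangulation. Let $T$ be any such extension of $\Gamma$. By admissibility, there are functions $\chi_1,\chi_2,\chi_3$ from the triangles of $T$ to $\{\pm1\}$ such that $\chi_\alpha$ changes sign exactly across the edges of $\Gamma_\alpha$. Replacing $\chi_1$ by $-\chi_1$ if necessary, we have $\sigma=\chi_1\chi_2\chi_3$. Writing $\{\alpha,\beta,\gamma\}=\{1,2,3\}$, define
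\[
s(v)=\begin{cases}-1&\text{if $v$ has color $0$,}\\
\chi_\beta(\tau)\chi_\gamma(\tau)&\text{if $v$ has color $\alpha$,}\end{cases}
\]
where $\tau$ is any triangle containing $v$. The choice of $\tau$ does not matter, because no edge of $\Gamma_\beta$ or $\Gamma_\gamma$ contains a point of color $\alpha$. Let $C_\Gamma=C(T,s)$.

First we locate the segments of $C_\Gamma$. The four facets $\e\Delta$ with $\e_1\e_2\e_3=1$ represent the four quadrants of $\RP^2$. Fix a triangle $\tau$ and such an $\e$, and put
\[
S_0=-1,\qquad S_\alpha=\e_\alpha\,\chi_\beta(\tau)\chi_\gamma(\tau).
\]
A vertex of $\e\tau$ of color $i$ has sign $S_i$. As $\e$ varies, $(S_1,S_2,S_3)$ runs through the four triples of signs with product $1$. So exactly one of $S_0,S_1,S_2,S_3$ differs from the other three; call its color \emph{exceptional}. Each color is exceptional in exactly one quadrant. Its sign there is $-1$ for the color $0$, and $+1$ for the other colors. The vertices of $\tau$ have distinct colors. Therefore the midline which cuts off the vertex $v$ of $\tau$ appears in the quadrant where the color of $v$ is exceptional, and in that quadrant
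\begin{equation}\label{Sign}
\text{the copy of $v$ has sign } \w(v).
\end{equation}

Next we follow the curve. Suppose that it cuts off $v$ in a copy of $\tau$ and leaves through the edge $vw$. If $vw$ is not a wall, then the signs $S_i$ are the same in the next triangle, and the curve again cuts off $v$. If $vw$ is an edge of $\Gamma_\alpha$, then $v$ and $w$ have the colors $0$ and $\alpha$ in some order. In the next triangle $S_\beta$ and $S_\gamma$ have changed sign, so they now agree with the sign of $v$ rather than that of $w$. Hence the curve cuts off $w$ there. If $vw\subset\partial\Delta$, then the curve passes into another copy of $\tau$. It must continue along the only other midline which meets $vw$, the one cutting off $w$. These are the rules which define the tours.

Finally we compare orientations. In a triangle of the face $W$, orient each midline counterclockwise about the vertex that it cuts off if $\sigma(W)=1$, and clockwise if $\sigma(W)=-1$. The three midlines of each triangle then form a directed cycle. In particular the orientations match at the edges on $\partial\Delta$. They clearly match at an edge which is not a wall. They also match at an edge $vw$ of $\Gamma$: a crossing of $vw$ which is counterclockwise about $v$ is clockwise about $w$, and $\sigma$ changes sign. So we have a complex orientation of $C_\Gamma$.

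Give each positive region of the octahedral sphere the orientation which is counterclockwise on $\Delta$, and each negative region the opposite one. The antipodal map reverses the orientation of the sphere. Since $d$ is odd, it also reverses all signs. We therefore obtain an orientation of $\RP^2\setminus C_\Gamma$ which flips across the curve. The maps $\e$ with $\e_1\e_2\e_3=1$ preserve the orientation of the sphere. By~\eqref{Sign}, the resulting alternating orientation, folded back into $\Delta$, runs counterclockwise about $v$ exactly when $\w(v)=1$. Hence $\kappa=\sigma(W)\w(v)$.
\end{proof}

The component of $C_\Gamma$ at a free point is an oval with nothing inside it. We call it a \emph{small oval}. When $\Gamma$ is empty, there is one small oval for each interior lattice point and one tour along $\partial\Delta$. This is the Harnack curve, and by~\eqref{Weight} it has $\delta=(k-1)^2$. To violate Theorem~\ref{Orevkov}, we must improve on this count.

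\section{Pinwheels}\label{Pinwheels}

A \emph{pinwheel} in $\Delta$ consists of the following polygons, where $m\ge3$ and indices are taken modulo $m$.
\begin{itemize}
\item The \emph{core} $Q$ is a convex lattice polygon with primitive sides. Its vertices $p_1,\dots,p_m$, listed counterclockwise, have nonzero colors.
\item The \emph{blades} are primitive triangles $p_it_ip_{i+1}$ attached to the outside of $Q$. Their \emph{tips} $t_i$ have color $0$.
\item The \emph{spikes} $K_i$ are lattice triangles $t_iq_ir_i$ with primitive sides and with $q_ir_i\subset\partial\Delta$. The points $q_i$ and $r_i$ have the same two colors as $p_i$ and $p_{i+1}$, in either order.
\end{itemize}
We require that the core and the blades lie in the interior of $\Delta$, and that these $2m+1$ polygons meet only in the common vertices and sides named above. The points $q_1,r_1,\dots,q_m,r_m$ are labeled counterclockwise along $\partial\Delta$.

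The \emph{graph} of the pinwheel has the $4m$ edges $t_ip_i$, $t_ip_{i+1}$, $t_iq_i$ and $t_ir_i$. It is admissible: two edges of the same $\Gamma_\alpha$ meet at $p_i$, and each $\Gamma_\alpha$ has zero or two edges at $t_i$. Its faces are the spikes, the \emph{hub} $H$, which is the union of the core and the blades, and $m$ \emph{sectors}. The sector $W_i$ is bounded by the path $r_{i-1},t_{i-1},p_i,t_i,q_i$ and an arc of $\partial\Delta$. We take $\sigma=1$ on the sectors, and $\sigma=-1$ on the hub and the spikes.

\begin{proposition}\label{Count}
If $\Gamma$ is the graph of a pinwheel, then $C_\Gamma$ has exactly three components besides its small ovals, and
\[
\sum_O\kappa(O)=(k-1)^2-2\w(Q)-2\sum_{i=1}^m\w(K_i).
\]
\end{proposition}

\begin{proof}
Following the rules, we find three tours which go once around the pinwheel. Their passages from one index to the next are as follows.
\begin{align*}
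O_1&:\ (t_{i-1},H),\ (p_i,W_i),\ (t_i,H);\\
O_2&:\ (t_{i-1},K_{i-1}),\ (r_{i-1},W_i),\ \dots,\ (q_i,W_i),\ (t_i,K_i);\\
O_3&:\ (p_i,H),\ (t_i,W_i),\ (q_i,K_i),\ (r_i,K_i),\ (t_i,W_{i+1}),\ (p_{i+1},H).
\end{align*}
The dots stand for the corners of $W_i$ along $\partial\Delta$. Every corner at a point which is not free occurs in this list. By Proposition~\ref{Tours}, we have $\kappa(O_1)=\kappa(O_2)=1$ and $\kappa(O_3)=-1$. So these three components contribute $1$.

The interior lattice points of $\Delta$ which are not free are the $p_i$ and the $t_i$, and their weights add up to zero. Hence the free points have total weight $\w(\Delta)$. Those in faces with $\sigma=-1$ are the interior lattice points of the core and of the spikes. The small ovals therefore contribute $\w(\Delta)-2\w(Q)-2\sum_i\w(K_i)$, and the result follows from~\eqref{Weight}.
\end{proof}

We can now prove our main result.

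\begin{theorem}\label{main}
For every odd $d=2k+1\ge 9$ there is a separating primitive T-curve of degree $d$ with
\[
\delta=(k-1)^2+2.
\]
Its complex scheme is not the complex scheme of any nonsingular real algebraic curve of degree $d$.
\end{theorem}

\begin{proof}
By Proposition~\ref{Count} and Theorem~\ref{Orevkov}, it suffices to find a pinwheel whose core has weight $-1$ and whose spikes have weight $0$.

For $d=9$ take the following pinwheel, whose graph is that of Example~\ref{MainExample}.
\[
\begin{array}{c|cccc}
i&p_i&t_i&q_i&r_i\\ \hline
1&(3,2)&(5,3)&(6,3)&(5,4)\\
2&(4,3)&(1,5)&(0,5)&(0,4)\\
3&(2,4)&(3,1)&(2,0)&(3,0)
\end{array}
\]
The only interior lattice point of the core is $(3,3)$, which has color $0$. The spikes are primitive triangles.

For $d\ge 11$ take the following pinwheel, shown on the right of Figure~\ref{Fig}. It does not depend on $d$.
\[
\begin{array}{c|cccc}
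i&p_i&t_i&q_i&r_i\\ \hline
1&(2,3)&(1,1)&(0,2)&(0,1)\\
2&(2,2)&(3,1)&(2,0)&(3,0)\\
3&(3,2)&(5,5)&(7,0)&(8,0)\\
4&(4,4)&(1,3)&(0,4)&(0,3)
\end{array}
\]
Again the only interior lattice point of the core is $(3,3)$. The spikes $K_1$, $K_2$ and $K_4$ are primitive triangles. The interior lattice points of $K_3$ are $(6,3)$ and $(7,1)$, which have weights $1$ and $-1$.
\end{proof}

\begin{corollary}
In every odd degree $d\ge9$, there is a primitive T-curve whose complexification is not equivariantly isotopic to any real algebraic curve. In particular, the first part of Theorem~\ref{Viro} is false without the convexity hypothesis.
\end{corollary}

\begin{example}\label{Signs}
For the graph of Example~\ref{MainExample}, take $\chi_1=\chi_2=\chi_3=-1$ on the hub. Then $s$ is positive exactly at the twenty points
\begin{gather*}
(3,0),\ (5,0),\ (7,0),\ (9,0),\ (3,2),\ (5,2),\ (7,2),\\
(4,3),\ (0,5),\ (2,5),\ (4,5),\ (0,7),\ (2,7),\ (0,9),\\
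(0,0),\ (2,0),\ (0,2),\ (2,2),\ (0,4),\ (2,4).
\end{gather*}
Any primitive triangulation $T$ containing the twelve edges of $\Gamma$ gives a curve with $25$ components. Of these, $18$ have $\kappa=1$ and $7$ have $\kappa=-1$. Thus $\delta=11$, whereas algebraic curves of degree $9$ have $\delta\le 9$.

One can see directly that no such $T$ is convex. We have $2p_i+t_i=2p_{i+1}+t_{i-1}$, so the edge $p_it_i$ crosses the segment $p_{i+1}t_{i-1}$. A convex function $\nu$ inducing $T$ would satisfy
\[
2\nu(p_i)+\nu(t_i)<2\nu(p_{i+1})+\nu(t_{i-1})\qquad (i=1,2,3),
\]
and the sum of these three inequalities is absurd. This is the familiar obstruction for two concentric triangles; see~\cite{DRS}.
\end{example}

Separating pseudoholomorphic curves of odd degree at most $7$ satisfy~\eqref{Ineq}, by \cite[Remark 1.10]{Orevkov}. In view of Theorem~\ref{Viro}, the curves of Theorem~\ref{main} therefore cover exactly those odd degrees in which a primitive T-curve can violate Orevkov's inequality.

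\section{Connection with Pseudoholomorphic Curves}\label{Pseudo}

Combining Theorem~\ref{main} with the second part of Theorem~\ref{Viro}, we obtain the following statement. It was proved for $d\equiv9\pmod{12}$ in \cite[Proposition 1.5]{Orevkov}.

\begin{corollary}
In every odd degree $d\ge9$, some complex scheme is realized by a nonsingular real pseudoholomorphic curve but not by a real algebraic curve.
\end{corollary}

Call two nested ovals \emph{parallel} if the annulus between them contains no other oval. If two parallel ovals of a separating pseudoholomorphic curve have opposite signs, then reversing both of them gives another pseudoholomorphic complex scheme~\cite{Orevkov}. This operation is called \emph{swapping}. All of Orevkov's examples satisfy~\eqref{Ineq} after suitable swaps, and he asked whether this is true of every separating pseudoholomorphic curve \cite[Question 1.7]{Orevkov}.

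To answer this we need to understand the regions of $\RP^2\setminus C_\Gamma$. At a corner $(v,W)$, we call the side of the curve which faces away from $v$ its \emph{far side}.

\begin{lemma}\label{Regions}
Let $\Gamma$ be admissible.
\begin{enumerate}
\item[1.] For each face $W$ and each color $i$, there is a region $R(W,i)$ which lies on the far side of $C_\Gamma$ at every corner $(v,W)$ such that $v$ has color $i$.
\item[2.] At two consecutive corners of a tour, the far sides are opposite sides of the curve.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\chi_\alpha$ are constant on $W$. So there is one quadrant in which the color $i$ is exceptional for all the triangles of $W$. In that quadrant, all vertices of these triangles whose color is not $i$ have the same sign. Each triangle has at least two such vertices, joined by edges, and two adjacent triangles share at least one. Hence they all lie in one region, which proves the first claim.

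For the second claim, suppose that the tour passes through the wall $vw$. The curve crosses a copy of $vw$ at its midpoint. The far side at $v$ is the side containing $w$, and the far side at $w$ is the side containing $v$.
\end{proof}

\begin{example}
For the curve of Example~\ref{Signs}, the component $O_3$ is one-sided, since its tour has odd length. The oval $O_2$ surrounds $O_1$ and three small ovals, and $O_1$ surrounds the small oval at $(3,3)$. In the notation of~\cite{Orevkov}, the complex scheme is
\[
J\sqcup 6_+\sqcup 12_-\sqcup 1_-\big\langle 3_+\sqcup 1_+\langle 1_-\rangle\big\rangle .
\]
Swapping the two innermost ovals restores~\eqref{Ineq}.
\end{example}

A larger core removes this possibility.

\begin{theorem}\label{noswap}
There is a separating primitive T-curve of degree $17$ which violates~\eqref{Ineq} and has no parallel ovals. Hence there is a separating real pseudoholomorphic curve which cannot be made to satisfy~\eqref{Ineq} by swapping.
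\end{theorem}

\begin{proof}
Consider the following pinwheel, with $d=17$.
\[
\begin{array}{c|cccc}
i&p_i&t_i&q_i&r_i\\ \hline
1&(2,2)&(1,1)&(1,0)&(2,0)\\
2&(7,6)&(9,7)&(10,7)&(9,8)\\
3&(4,5)&(5,7)&(0,10)&(0,9)
\end{array}
\]
The interior lattice points of the core are $(3,3)$, $(4,4)$ and $(5,5)$, so $\w(Q)=-1$. The spikes $K_1$ and $K_2$ are primitive triangles. The interior lattice points of $K_3$ are $(3,8)$ and $(1,9)$, so $\w(K_3)=0$. By Proposition~\ref{Count}, we have $\delta=51>49=(k-1)^2$.

The hub contains two free points of color $0$. The sector $W_2$ contains the rectangle $[6,9]\times[1,2]$, and $W_3$ contains $[1,4]\times[11,12]$. So each of these sectors has at least two free points of every color. By Lemma~\ref{Regions}, each of the regions $R(H,0)$, $R(W_2,i)$ and $R(W_3,i)$ borders at least two small ovals.

We claim that both sides of each of $O_1$, $O_2$, $O_3$ lie in regions of this list. For $O_1$, use the consecutive corners $(t_1,H)$ and $(p_2,W_2)$. For $O_2$, use the consecutive corners of $W_2$ at $(2,0)$ and $(3,0)$. For $O_3$, use the corners $(t_2,W_2)$ and $(t_2,W_3)$, which are three steps apart. In each case the two far sides are opposite, by Lemma~\ref{Regions}, and the claim follows.

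Thus every region which borders $O_1$, $O_2$ or $O_3$ has at least three boundary components. The outer oval of a parallel pair is not small, so it would be one of these three curves, and it would border a region with only two boundary components. Hence there is no parallel pair. The last assertion follows from Theorem~\ref{Viro}.
\end{proof}

\section{The size of the discrepancy}\label{Size}

So far we have exceeded Orevkov's bound by two. In this section we join many hubs at their tips, with no spikes between them, and obtain an excess which grows like the number of ovals. For comparison, the bound of Theorem~\ref{Orevkov} is $\frac{12}{48}d^2+O(d)$.

\begin{theorem}\label{quadratic}
For odd $d$, there are separating primitive T-curves of degree $d$ with
\[
\delta=\frac{13}{48}\,d^2+O(d).
\]
\end{theorem}

\begin{proof}
We first construct a periodic graph in the plane. Move the origin to a point of color $0$, so that the points of color $0$ are those with even coordinates. Put
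\[
h_1=(1,0),\qquad h_2=(0,1),\qquad h_3=(-1,-1),
\]
with indices modulo $3$, and renumber the nonzero colors so that $h_\alpha$ has color $\alpha$. Let $D$ be the triangle with vertices $2h_1,2h_2,2h_3$, and let $G$ be the group generated by the half-turns about these three vertices. This group preserves colors. Its translations form the lattice $L$ spanned by $(4,-4)$ and $(4,8)$, which has determinant $48$. The images of $D$ under $G$ are the triangles of a tiling of the plane by triangles and hexagons, an affine image of the usual trihexagonal tiling. Modulo $L$, the tiling has three vertices, six sides, two triangles and one hexagon.

Replace the side $[2h_\alpha,2h_{\alpha+1}]$ of $D$ by the path $2h_\alpha,h_\alpha,2h_{\alpha+1}$, which bends into $D$. Do the same in every image of $D$, using $G$. The result is a plane graph $\Gamma^\infty$ with primitive edges. We call the vertices of the tiling \emph{tips}, and the new vertices \emph{bends}. Each triangle has shrunk to a \emph{hub}, whose only interior lattice point is its center, of color $0$. Each hexagon has grown to a face which we call a \emph{field}. The sides of the tiling which are parallel to $[2h_\alpha,2h_{\alpha+1}]$ form a family of parallel lines. These lines have become disjoint infinite paths, whose edges join the colors $0$ and $\alpha$. We call them the \emph{$\alpha$-paths}.

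Next we count the tours of $\Gamma^\infty$, taking $\sigma=1$ on the fields and $\sigma=-1$ on the hubs. Around each hub there is one tour, which alternates between the corners of that hub at its tips and the corners of the adjacent fields at its bends. It has $\kappa=1$. Around each field there is one tour, which alternates between the corners of that field at its tips and the corners of the adjacent hubs at its bends. It has $\kappa=-1$. All other tours are at free points.

Modulo $L$ there are $48$ lattice points, $12$ of them of color $0$, so their total weight is $24$. The three tips and six bends have total weight $3$, and the two centers of hubs have total weight $-2$. The free points in the field therefore have total weight $23$. The sum of $\kappa$ over the tours, modulo $L$, is
\[
\underbrace{23}_{\text{points in the field}}+\underbrace{2}_{\text{centers}}
+\underbrace{2}_{\text{around the hubs}}-\underbrace{1}_{\text{around the field}}=26 .
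\]

It remains to cut $\Gamma^\infty$ down to an admissible graph in $\Delta$. The hexagon adjacent to the side $[2h_1,2h_2]$ has center $(4,4)$, of color $0$. The segment from $(4,4)$ to the bend $h_1$ is primitive, and it crosses that side at an interior point. By the symmetry under $G$ and under the linear map $h_\alpha\mapsto h_{\alpha+1}$, the center of each hexagon is joined to the six bends of its field by primitive segments. We call these segments \emph{rungs}. They cross neither each other nor $\Gamma^\infty$.

In each field, the two rungs which end at bends of color $\alpha$ connect two consecutive $\alpha$-paths. Such pairs of rungs cut the strip between the two paths into cells of bounded diameter, whose edges all join the colors $0$ and $\alpha$. For each $\alpha$, select every other strip. Let $\Gamma_\alpha$ be the sum modulo $2$ of the boundaries of those cells which belong to a selected strip and lie in the interior of $\Delta$. Then $\Gamma_\alpha$ has even degree everywhere, so $\Gamma=\Gamma_1\cup\Gamma_2\cup\Gamma_3$ is admissible. An edge of an $\alpha$-path lies on exactly one cell of the selected strips, and a rung lies on none or two. Hence, outside a neighborhood of $\partial\Delta$ of bounded width, $\Gamma$ agrees with $\Gamma^\infty$ in $\Delta$. We choose the shading which agrees there with the one above.

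Only $O(d)$ lattice points lie within a bounded distance of $\partial\Delta$, and each has a bounded number of corners. So only $O(d)$ tours visit them. Since the tours of $\Gamma^\infty$ have bounded diameter, the remaining tours of $\Gamma$ are those of $\Gamma^\infty$ in the central part of $\Delta$. The triangle $\Delta$ has area $d^2/2$, and Proposition~\ref{Tours} gives
\[
\delta(C_\Gamma)=\frac{26}{48}\cdot\frac{d^2}{2}+O(d)=\frac{13}{48}\,d^2+O(d).\qedhere
\]
\end{proof}

Reversing one component changes $\delta$ by at most two. So Theorems~\ref{Orevkov} and~\ref{quadratic} have the following consequence.

\begin{corollary}
Let $C$ be a T-curve as in Theorem~\ref{quadratic}. If an isotopy carries $C$ to the real part of a separating algebraic curve of degree $d$, then for either choice of complex orientations, it reverses at least $d^2/96-O(d)$ components of $C$.
\end{corollary}

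We do not know the largest constant which can replace $13/48$ in Theorem~\ref{quadratic}, either for T-curves or for pseudoholomorphic curves.

\end{document}
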